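\documentclass[12pt]{article}
\usepackage[total={6in, 9in}]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newcommand{\ve}{\varepsilon}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\pb}{\overline{\varphi}}
\newcommand{\step}[1]{\begin{center}{\bf #1}\end{center}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{claim}[thm]{Claim}
\newtheorem{LEM}[thm]{Lemma}

\begin{document}
\title{A proof of the Burris--Schelp conjecture, and\\ distinguishing edge colorings of regular graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A proper edge coloring by positive integers is vertex-distinguishing (resp.\ sum-distinguishing) if no two vertices see the same set (resp.\ sum) of colors. Let $\chi'_{vd}(G)$ (resp.\ $\chi'_{sd}(G)$) be the least $k$ for which $G$ has such a coloring from $1,\ldots,k$. Let $\pi(G)$ be the least $k$ such that, for every $d$, at most $\binom kd$ vertices of $G$ have degree $d$. We prove that $\chi'_{vd}(G)\le\pi(G)+1$ whenever $\chi'_{vd}(G)$ is defined, as conjectured by Burris and Schelp in 1997. For a $d$-regular non-complete graph $G$ of large order $n$, we also prove that $\chi'_{vd}(G)=d+2$ if $d\ge(1+\ve)\sqrt{2n}$, and that $\chi'_{sd}(G)=d+2$ if $d\ge n/2+5\sqrt n$. Both degree bounds are asymptotically best possible. Gao, Shan and Wang had obtained these values for even $n$, under the bounds $d\ge(1+\ve)n/2$ and $d\ge 2n/3$, respectively.
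\end{abstract}

\section{Introduction}

All graphs are finite and simple; multigraphs may have parallel edges but no loops. We write $d_G(v)$ for the degree of a vertex $v$ in $G$, and $n_d=n_d(G)$ for the number of vertices of degree $d$. The set of integers from $p$ to $q$ is $[p,q]$. We abbreviate $X\cup\{a\}$ and $X\setminus\{a\}$ to $X+a$ and $X-a$.

An \emph{edge-$k$-coloring} of $G$ is a map $\varphi:E(G)\to[1,k]$ that takes different values on adjacent edges. Let $S_\varphi(v)$ be the set of colors on the edges at $v$, and let $\pb(v)=[1,k]\setminus S_\varphi(v)$ be the set of colors \emph{missing} at $v$. We call $\varphi$ a \emph{vd-edge-$k$-coloring} if the sets $S_\varphi(v)$ are pairwise distinct, and an \emph{sd-edge-$k$-coloring} if their sums are pairwise distinct. The least values of $k$ admitting such colorings are the \emph{vertex-distinguishing chromatic index} $\chi'_{vd}(G)$ and the \emph{sum-distinguishing chromatic index} $\chi'_{sd}(G)$. Counting the available sets gives
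\[
\chi'_{sd}(G)\ge\chi'_{vd}(G)\ge\pi(G):=\min\left\{k \;\middle|\; \tbinom kd\ge n_d\text{ for all }d\right\}.
\]
The study of $\chi'_{vd}$ goes back to Aigner, Triesch and Tuza~\cite{ATT} and to Burris and Schelp~\cite{BS}. Its central problem is the following analogue of Vizing's theorem.

\begin{conj}[Burris and Schelp~\cite{BS}]\label{conj}
If $G$ has no isolated edge and at most one isolated vertex, then $\chi'_{vd}(G)\le\pi(G)+1$.
\end{conj}

Conjecture~\ref{conj} is known for complete graphs~\cite{BS}, for unions of paths and unions of cycles~\cite{BBS}, and for graphs with $\Delta(G)\ge\sqrt{2|V(G)|}+4$ and $\delta(G)\ge5$~\cite{BKLS}. The general bound $|V(G)|+1$ was proved in~\cite{BHLW}. Gao, Shan, Wang and Zhou~\cite{GSWZ} obtained the general bound $\lfloor5.5\pi(G)+6.5\rfloor$, and the bound $\pi(G)+3$ for $d$-regular graphs with $d\ge\log_2|V(G)|\ge8$. Czerwi\'nski~\cite{Cz} proved an asymptotic form of the conjecture for regular graphs of fixed degree. Most recently, He~\cite{He} proved it for connected regular bipartite graphs, and showed that $2\pi(G)$ colors suffice if $G$ is connected or $\delta(G)\ge3$. We settle the conjecture for all graphs.

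\begin{thm}\label{main}
If $G$ has no isolated edge and at most one isolated vertex, then $\chi'_{vd}(G)\in\{\pi(G),\pi(G)+1\}$.
\end{thm}

For dense regular graphs one can ask which of the two values occurs. Let $G$ be $d$-regular of large even order $n$. Gao, Shan and Wang~\cite{GSW} proved that $\chi'_{vd}(G)=d+2$ if $d\ge(1+\ve)n/2$, and that $\chi'_{sd}(G)=d+2$ if $d\ge2n/3$. Further exact values of $\chi'_{vd}$, for connected regular bipartite graphs, are given in~\cite{He}. We remove the parity condition from the two results of~\cite{GSW} and extend them to asymptotically the whole possible range.

\begin{thm}\label{reg}
For every $\ve>0$ there is $n_0$ such that the following hold for every $d$-regular graph $G\ne K_n$ on $n\ge n_0$ vertices.
\begin{enumerate}
\item[{\rm (i)}] If $d\ge(1+\ve)\sqrt{2n}$, then $\chi'_{vd}(G)=d+2$.
\item[{\rm (ii)}] If $d\ge\frac n2+5\sqrt n$, then $\chi'_{sd}(G)=d+2$.
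\end{enumerate}
\end{thm}

With $d+2$ colors, each vertex misses a pair of colors. There are $\binom{d+2}2$ pairs, and they have $2d+1$ different sums. So the conclusion of (i) forces $d>\sqrt{2n}-2$, and that of (ii) forces $d\ge(n-1)/2$. We do not determine the lower order terms of the two thresholds. For $K_n$, both indices were found by Mah\'eo and Sacl\'e; see~\cite[Theorem~1.3]{GSW}.

Our starting point is the recoloring operation of Balister, Kostochka, Li and Schelp~\cite{BKLS}, which links Kempe chains through vertices whose color sets differ by an exchange of the two colors. Minimizing a sum of squares also comes from~\cite{BKLS}. Gao, Qin and Shan~\cite{GQS} used this operation to move unused color sets, which they call holes, and thereby proved the analogue of Conjecture~\ref{conj} for digraphs. Similar switchings are used for cycle decompositions~\cite{BHM}. In an undirected graph, the recoloring that brings a vertex to a hole may fill the same hole with another vertex. We overcome this by arranging two ways to color an edge, only one of which can be spoiled by the last recoloring.

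Section~2 develops the recoloring tools. Theorems~\ref{main} and~\ref{reg} are proved in Sections~3 and~4.

\section{Preliminaries}

We quote three results. The first contains Vizing's theorem.

\begin{thm}[Chetwynd and Hilton~\cite{CH}]\label{star}
If some vertex of a multigraph $G$ is incident with all its multiple edges, then $G$ has an edge-$(\Delta(G)+1)$-coloring.
\end{thm}

\begin{thm}[Burris and Schelp~\cite{BS}; Balister, Bollob\'as and Schelp~\cite{BBS}]\label{known}
Conjecture~\ref{conj} holds for $K_n$ with $n\ge3$ and for all $2$-regular graphs.
\end{thm}

\begin{thm}[Csaba, K\"uhn, Lo, Osthus and Treglown~\cite{CKLOT}]\label{onefac}
If $n$ is even and sufficiently large, and $D\ge2\lceil n/4\rceil-1$, then every $D$-regular graph on $n$ vertices decomposes into perfect matchings.
\end{thm}

We next isolate the property of edge colorings on which our proofs rest. Let $K$ be a finite set of colors, and consider finitely many labeled \emph{objects}, each with a fixed size. A \emph{state} assigns to each object a subset of $K$ of that size. We use the same letter for an object and for its current value. Given a transposition $\tau=(a\,c)$ of $K$, an object is \emph{active} if it contains exactly one of $a,c$. To \emph{flip} a set of active objects is to apply $\tau$ to each of them.

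A \emph{switching system} on $K$ is a nonempty set $\Omega$ of states with the following property. For every state of $\Omega$ and every transposition, the active objects can be partitioned into \emph{blocks} of one or two objects, so that flipping any union of blocks gives a state of $\Omega$. Thus we can \emph{move} any object by a transposition, namely by flipping its block, and this disturbs at most one other object.

A \emph{family} is a set of objects of equal size whose values are distinct in every state. The \emph{degree} of a color in a family is the number of members containing it. A family of $2$-sets is regarded as a graph on $K$. A \emph{marker} is an object of size one, and we identify it with its element.

Let $G$ be a multigraph, $W\subseteq V(G)$, and fix $k$. A \emph{$W$-coloring} is an edge-$k$-coloring $\varphi$ in which the sets $S_\varphi(u)$, $u\in W$, are distinct. The remaining subsets of $[1,k]$ are its \emph{holes}.

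\begin{LEM}\label{system}
Suppose that $G$ has a $W$-coloring. Take as objects the holes and the sets $S_\varphi(v)$ with $v\notin W$. The states given by all $W$-colorings, with all labelings of the holes of each size, form a switching system. The holes of each size form a family.
\end{LEM}

\begin{proof}
Fix a $W$-coloring $\varphi$ and $\tau=(a\,c)$. The edges colored $a$ or $c$ form paths and cycles, called \emph{Kempe chains}. The ends of the paths are the vertices that see exactly one of $a,c$. Define an \emph{auxiliary multigraph} on these vertices: join the two ends of each such path, and join $u,u'\in W$ whenever $S_\varphi(u')=\tau S_\varphi(u)$. Its components are paths and cycles. An end of a path is either a vertex $v\notin W$ or a vertex $u\in W$ for which $\tau S_\varphi(u)$ is a hole. Associate with it the object $S_\varphi(v)$ or that hole, respectively.

Interchange $a$ and $c$ on all Kempe chains of one component. This applies $\tau$ to the color sets of its vertices. Vertices joined by an edge of the second kind trade their sets. An end $u\in W$ takes the hole $\tau S_\varphi(u)$ and leaves the hole $S_\varphi(u)$. So we obtain a $W$-coloring in which exactly the objects associated with the ends are flipped. Let the two objects of each path be a block. The remaining active objects are pairs of holes $T,\tau T$. Each such pair is a block, whose flip only exchanges two labels. Different blocks can be flipped independently.
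\end{proof}

The following operations produce new switching systems, each of whose states comes from a state of the original system.
\begin{itemize}
\item We may discard an object, or replace it by its complement.
\item We may replace an object $X$ by a family of $|X|$ markers that list its elements in any order. If $X$ is active, its one active marker takes its place in its block. If $X$ contains both colors of $\tau$, its two active markers form a block.
\item Given a state, we may \emph{freeze} a color $a$. This means keeping only the states in which the same objects contain $a$, and deleting $a$ from $K$ and from these objects.
\end{itemize}

The next lemma is the basis of all later arguments.

\begin{LEM}\label{three}
Suppose that a switching system on $K$ contains a graph $\Gamma$ with at least $|K|-1$ edges, a marker $x$, and a family of two further markers $b_1,b_2$. Then in some state $xb_1\in\Gamma$ or $xb_2\in\Gamma$.
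\end{LEM}

\begin{proof}
We first bring the three markers into one component of $\Gamma$. Choose a state with the fewest components containing a marker and, subject to this, with the most vertices in those components. Suppose there are at least two such components. Then $\Gamma$ is disconnected, so it has a cycle $C$. Let $Q'$ be the component of $C$, and let $a$ be a vertex of another component $Q$ that contains a marker. For each of the at most two markers in $Q'$, fix a shortest path to $C$. Choose $c\in V(C)$ on none of these paths, and let $e_1,e_2$ be the edges of $C$ at $c$.

Flip the block of $e_1$ for $(a\,c)$. If $e_2$ is not in this block, then $C$ becomes a path from $a$ to $c$, so $Q$ and $Q'$ merge. Otherwise only $e_1$ and $e_2$ change, and they join $C-c$ to $a$. In both cases one component contains $V(Q)$, $V(C-c)$, and all markers that were in $Q\cup Q'$. This contradicts our choice.

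Call a path of $\Gamma$ \emph{useful} if it has odd length and joins $x$ to some $b_i$, or has even length and joins $b_1$ to $b_2$. A tree containing all three markers contains a useful path, as its bipartition shows. Choose a shortest useful path $P$ over all states, and suppose that it has length at least two. Let $c$ be its second vertex, counted from $x$ if the length is odd. Two markers serve as the ends of $P$. If the third were at $c$, then both subpaths into which $c$ divides $P$ would be useful. Move the third marker to $c$, unless it is there already. At most one edge or one other marker is disturbed, so one of the two subpaths is now useful, a contradiction. Hence $P$ has length one.
\end{proof}

To pass from graphs to families of $p$-sets, we define numbers $h(p,s)$ for $p\ge2$ and $s\ge1$. Let $h(p,1)=p$. For $s\ge2$, let
\[
\gamma=1+\frac3s,\qquad \rho=\frac{s+\gamma}{\binom{s+2}2},\qquad
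h(p,s)=\left\lfloor\rho\binom{p+s}p-\gamma\right\rfloor+1.
\]
Note that $h(2,s)=s+1$ and $h(3,s)-1\le(s+1)(s+3)/3$.

\begin{LEM}\label{numbers}
For $p\ge3$ we have $h(p,s)-1\le\frac p{p+s+1}\binom{p+s}p$, with equality only if $(p,s)=(3,2)$. For $p\ge2$ we have $h(p,s)\le\binom{p+s-1}{p-1}$.
\end{LEM}

\begin{proof}
The first inequality is clearly strict if $s=1$ or $\rho\le p/(p+s+1)$. The latter holds for $s\ge5$, since then $\rho\le2/(s+1)\le3/(s+4)$. For $s=2,3,4$ we have $\rho=\frac34,\frac12,\frac{23}{60}$, and only the following cases remain.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|cccccccc}
(p,s)&(3,2)&(4,2)&(5,2)&(6,2)&(7,2)&(8,2)&(3,3)&(3,4)\\ \hline
\text{left side}&5&8&13&18&24&31&8&11\\
\text{right side}&5&\frac{60}7&\frac{105}8&\frac{56}3&\frac{126}5&\frac{360}{11}&\frac{60}7&\frac{105}8
\end{array}
\]
The second assertion is immediate for $p=2$. For $p\ge3$ it follows from the first, as $\binom{p+s-1}{p-1}=\frac p{p+s}\binom{p+s}p$.
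\end{proof}

\begin{LEM}\label{oneend}
Let $p\ge2$, $s\ge1$ and $|K|=p+s$. Suppose that a switching system on $K$ contains a family $\HH$ of $p$-sets, an object $A$ of size $p-1$, and a family of two further markers $b_1,b_2$. Suppose also that $\{b_1,b_2\}\not\subseteq A$ in some state.
\begin{enumerate}
\item[{\rm (i)}] If $|\HH|\ge h(p,s)$, then in some state $A+b_1$ or $A+b_2$ belongs to $\HH$.
\item[{\rm (ii)}] If $s\ge2$ and $|\HH|=h(p,s)-1$, then either the conclusion of {\rm(i)} holds or $b_1,b_2\notin A$ in some state.
\end{enumerate}
\end{LEM}

\begin{proof}
We reduce to $p=2$. Suppose $p\ge3$, and fix $j\in\{0,1\}$ such that some state has exactly $j$ of the markers in $A$. Over all such states, let $D$ be the largest degree in $\HH$ of a color $a\in A\setminus\{b_1,b_2\}$. Take any such state, any such color $a$, and a color $c\ne a$. Let $\lambda(c)$ be the number of the objects $A,b_1,b_2$ that are active for $(a\,c)$, and put $\lambda(a)=0$. Flipping their blocks preserves $j$, puts $c$ in the role of $a$, and changes at most $\lambda(c)$ members of $\HH$. Therefore
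\begin{equation}\label{loss}
\deg_\HH(c)\le D+\lambda(c)\qquad\text{for all }c\in K.
\end{equation}
Since $\sum_c\lambda(c)=|K\setminus A|+2=s+3$, we get $p|\HH|\le(p+s)D+s+3$. For $s\ge2$ this says that $D+\gamma\ge\frac p{p+s}(|\HH|+\gamma)$. For $s=1$ and $|\HH|\ge p$, it gives $D\ge(p^2-4)/(p+1)>p-2$.

Freeze a color attaining $D$, and keep only the $D$ members of $\HH$ that contained it. This replaces $p$ by $p-1$. For $s\ge2$ it does not decrease $(|\HH|+\gamma)/\binom{p+s}p$, and for $s=1$ it preserves $|\HH|\ge p$. By repetition we reach a graph $\Gamma$ on $s+2$ colors, with $A$ reduced to a marker $x$. The graph has at least $s+1$ edges in case (i), and at least $s$ edges in case (ii). Now (i) follows from Lemma~\ref{three}.

Suppose that (ii) fails. Then $x\in\{b_1,b_2\}$ in every state of the reduced system. Consider a state with, say, $x=b_2$. When $x$ is moved to a color other than $b_1$, its block must be $\{x,b_2\}$. So these two markers can be put on any color other than $b_1$ without changing $\Gamma$. Hence $b_1$ is isolated in every state with $x=b_2$. The other $s+1$ colors span at least $s\ge2$ edges, so one of them, $c$, has degree at least two. Put $x$ and $b_2$ on a color other than $c$, and then move $b_1$ to $c$. Now $b_1$ is not isolated, a contradiction.
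\end{proof}

Our last tool balances two families at once. Let $\FF_1,\FF_2$ be families with no object in common, with degree functions $\deg_1,\deg_2$. Let $\Omega'$ be a nonempty set of states. For each state of $\Omega'$ and each transposition, suppose that at most one pair of active objects outside $\FF_1\cup\FF_2$ is declared \emph{tied}. Suppose further that flipping any union of blocks that does not separate a tied pair gives a state of $\Omega'$.

For $\tau=(a\,c)$, we also tie in pairs, within each $\FF_i$, as many active members containing $a$ as possible to active members containing $c$. This leaves $|\deg_i(a)-\deg_i(c)|$ active members of $\FF_i$ untied; we call them \emph{surplus}. The blocks and the ties are two matchings on the active objects, and the components of their union are \emph{strings}. A string is a union of blocks and has at most two untied objects, called its \emph{ends}. When a string is flipped, only its surplus ends affect the degrees. A state of $\Omega'$ is \emph{balanced} if it minimizes $\sum_c(\deg_1(c)^2+\deg_2(c)^2)$ over $\Omega'$.

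\begin{LEM}\label{balance}
In a balanced state, the following hold for every $\tau=(a\,c)$ and $i\in\{1,2\}$. Flipping any string gives a balanced state. All surplus members of $\FF_i$ lie in one string, and flipping it interchanges $\deg_i(a)$ and $\deg_i(c)$. In particular, $|\deg_i(a)-\deg_i(c)|\le2$.
\end{LEM}

\begin{proof}
Let $m=|\deg_i(a)-\deg_i(c)|$. Flipping a string with $j$ surplus members of $\FF_i$ keeps the state in $\Omega'$, preserves $\deg_i(a)+\deg_i(c)$, and replaces $m$ by $|m-2j|\le m$. By minimality, equality holds for both families. Hence $j\in\{0,m\}$.
\end{proof}

\section{Proof of Theorem~\ref{main}}

We color the components one at a time, and within a component we enlarge the set $W$ of distinguished vertices one vertex at a time. Lemma~\ref{oneend} adds a vertex to $W$ as long as it has a neighbor outside $W$. The difficulty is the last edge, whose two ends must be added together. Step~1 handles this when the ends have different degrees. Step~2 applies the result to non-regular components. Step~3 reduces regular graphs to that case by removing a matching.

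\step{Step 1: Color the last edge}

\begin{LEM}\label{twoends}
Let $2\le q<p\le k-2$ and $|K|=k$. Suppose that a switching system on $K$ contains objects $A,B$ of sizes $p-1,q-1$ and, for $i\in\{p,q\}$, a family $\HH_i$ of further objects of size $i$ with
\[
|\HH_i|\ge\tbinom{k-1}{i-1}+1.
\]
If $|B\setminus A|\le1$ in some state, then in some state there is a color $b$ with $A+b\in\HH_p$ and $B+b\in\HH_q$.

If $k\ge8$ and $p=q+1$, the same holds with the bound for $i=\max\{q,3\}$ lowered by one.
\end{LEM}

\begin{proof}
We call the last situation the \emph{deficient case}. By discarding objects, assume that the bounds on $|\HH_i|$ are equalities. We use induction on $q$ and the identity
\begin{equation}\label{ident}
i\tbinom{k-1}{i-1}=k\tbinom{k-2}{i-2}+\tbinom{k-2}{i-1}.
\end{equation}

\medskip\noindent{\bf The inductive step: $q\ge3$.}
Let $\Omega'$ consist of the states in which $|A\cap B|$ has the same value as in the given state. This value is at least $q-2\ge1$. Tie $A$ to $B$ whenever both are active. Write $\deg_i$ for the degree in $\HH_i$. Among the states that are balanced for $\HH_p,\HH_q$, choose one maximizing $\sum_{a\in A\cap B}(\deg_p(a)+\deg_q(a))$.

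If $a\in A\cap B$ and $c$ lies in exactly one of $A,B$, then $\deg_i(c)\le\deg_i(a)+1$. Indeed, otherwise a string for $(a\,c)$ has two surplus ends in $\HH_i$. It contains neither $A$ nor $B$, since the active one is untied, and flipping it increases the sum.

Choose $a\in A\cap B$ with $\deg_p(a)$ largest. If some $c\in A\cap B$ has $\deg_q(c)=\deg_q(a)+2$, flip the string that interchanges these two values. This changes no other degree, keeps $A$ and $B$, and makes $\deg_q(a)$ largest over $K$. Let $\lambda(c)$ be the number of the sets $A,B$ that omit $c$. In either case, for all $c\ne a$,
\[
\deg_p(c)\le\deg_p(a)+\lambda(c),\qquad \deg_q(c)\le\deg_q(a)+\max\{1,\lambda(c)\}.
\]
The error terms sum to $2k-p-q+2$ and to at most $2k-p$, respectively. Outside the deficient case, \eqref{ident} now gives, for $i\in\{p,q\}$ and $j=k-i$,
\[
k\left(\deg_i(a)-\tbinom{k-2}{i-2}\right)\ge\tbinom{k-2}{i-1}-2j+1>0.
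\]
Here we used $\binom{k-2}{i-1}\ge\binom{j+2}3\ge2j$ for $i=p\ge4$ and $j\ge2$, and $\binom{k-2}{i-1}\ge\binom{j+1}2\ge2j$ for $i=q\ge3$ and $j\ge3$. In the deficient case only the estimate for $i=q$ changes, and the left side is at least $\binom{k-2}{q-1}-2k+p\ge\binom{k-2}2-2k+4>0$. So we may freeze $a$ and apply induction, with parameters $k-1,p-1,q-1$, to the members that contained $a$.

\medskip\noindent{\bf The base: $q=2$.}
Suppose that the conclusion fails. The object $B$ is a marker $y$, and $\Gamma=\HH_2$ is a graph with $k$ edges. Put $\HH=\HH_p$, $H=|\HH|$, $s=k-p\ge2$ and $h=h(p,s-1)$. Let $r(c)$ be the degree of $c$ in $\HH$, and let $g(c)=H-r(c)$, so that $\sum_cg(c)=sH$. Lemma~\ref{numbers} gives
\begin{gather}
s(H-1)\ge k(h-1),\quad\text{with equality only if }p=s=3,\label{N1}\\
h(p-1,s)+h\le\tbinom{k-2}{p-2}+\tbinom{k-2}{p-1}\le H.\label{N2}
\end{gather}
In the deficient case, \eqref{N1} holds instead because $p=3$, $s\ge5$, $H-1=ks/2$, and $h-1\le s(s+2)/3<s^2/2$.

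If we freeze the color $y$, any two edges at $y$ become markers. Thus Lemma~\ref{oneend}(i) yields the following.

\begin{claim}\label{stuck}
Suppose that $y$ has at least two neighbors in $\Gamma$, at least one of them outside $A$. If $y\in A$, then $r(y)<h(p-1,s)$. If $y\notin A$, then $g(y)<h$.
\end{claim}

Apply Lemma~\ref{three} to $\Gamma$, $y$, and two markers from $K\setminus A$. It gives a state with an edge $e=yb$, where $b\notin A$. Let $\Omega'$ be the set of states in which the object $e$ joins $y$ to a color outside $A$; we always call this color $b$. The following ties keep us in $\Omega'$:
\begin{itemize}
\item for $(y\,c)$ with $c\ne b$, tie $y$ to $e$;
\item for $(b\,c)$ with $c\in A-y$, tie $e$ to $A$;
\item for $(y\,b)$, tie $y$ to $A$ if $y\in A$.
\end{itemize}
We balance the families $\HH$ and $\Gamma-e$. Let $\beta$ be the degree function of $\Gamma-e$. Since $\sum_c\beta(c)=2k-2$, a balanced state in which $\beta$ vanishes at one color has $\beta=2$ at all other colors. Call a balanced state \emph{good} if $\beta(y)\ge1$. For $c\ne y$, let $P_c$ be the string for $(y\,c)$ that contains the marker $y$.

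\begin{claim}\label{good}
A good state exists. In every good state $y\notin A$, and $P_c$ has at most one surplus end for each $c\in A+b$.
\end{claim}

\begin{proof}
Suppose that no state is good, and take a balanced state. For each $c\ne y$, the two surplus edges are the ends of a string. This string is $P_c$, since otherwise flipping it gives a good state. In particular $y$ is tied for $(y\,b)$, so $y\in A$ in every balanced state. Now take $c\notin A+b$. Then $A$ is active and untied, so it is not in $P_c$. Flipping its string gives a balanced state with $y\notin A$, a contradiction.

By \eqref{ident} we have $pH>k\binom{k-2}{p-2}+k-2$, also in the deficient case. A balanced state satisfies $kr(y)\ge pH-2(k-1)$, and hence $r(y)\ge\binom{k-2}{p-2}\ge h(p-1,s)$. By Claim~\ref{stuck}, every good state has $y\notin A$.

In a good state, the marker $y$ is therefore an end of $P_b$. Let $c\in A$, so that $A$ is an end of its string. If this string is not $P_c$, then flipping it gives a balanced state with $y\in A$, and so with $\beta(y)=0$. Before the flip we then had $\beta(c)=0$ and $\beta(y)=2$. Thus both ends of the string are edges, which is impossible. Hence $A$ is an end of $P_c$.
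\end{proof}

Put $f=g+\beta$, and choose a good state maximizing $f(y)$. For $c\ne y$, let $\lambda(c)=1$ if $c\in A+b$, and $\lambda(c)=2$ otherwise. These numbers sum to $k+s-2$. For $(y\,c)$, give each surplus object weight $1$ or $-1$ according to the effect of its flip on the value of $f$ at the color $y$. The weights sum to $f(c)-f(y)$. A string other than $P_c$ cannot have positive weight: it would have no negative end, so flipping it would give a good state with larger $f(y)$. Hence
\[
f(c)\le f(y)+\lambda(c)\qquad\text{and}\qquad g(c)\le g(y)+\lambda(c).
\]
For the second inequality, note that $g(c)=g(y)+2$ gives a string of weight $2$, which must be $P_c$. Summing over $c$, we obtain
\begin{equation}\label{sums}
kf(y)\ge s(H-1)+k,\qquad kg(y)\ge s(H-1)-k+2.
\end{equation}
By \eqref{N1} and Claim~\ref{stuck}, it follows that $g(y)=h-1$. From now on we work with all states, not only those of $\Omega'$.

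\medskip\noindent{\bf Case 1: $(p,s)\ne(3,3)$.}
Here \eqref{N1} is strict, so $f(y)\ge h+1$ by \eqref{sums}. Thus $y$ has at least three neighbors in $\Gamma$. We first arrange, with the color $y$ frozen, that two of them lie outside $A$.

For $s\ge3$ this follows from Lemma~\ref{oneend}(ii). Let $s=2$ and $K\setminus A=\{y,b,z\}$, and suppose that $y$ has two neighbors $c_1,c_2\in A$. Flip the block of $yc_i$ for $(c_i\,z)$. This achieves our aim unless the block contains $A$. If it does, then $A$ becomes $A-c_i+z$ and $\HH$ is unchanged, so $A-c_i+z+b\notin\HH$. Also $A+b\notin\HH$. If both attempts fail, then $g(y)\le(k-1)-3<h-1$, a contradiction.

By \eqref{N1}, $\sum_cg(c)>k(h-1)+s$. There are $s$ colors outside $A+y$. So there is a color $c\in A$ with $g(c)\ge g(y)+1$, or a color $c\notin A+y$ with $g(c)\ge g(y)+2$. Form the strings for $(y\,c)$ using only the ties within $\HH$. The surplus members contain $y$, and every active object outside $\HH$ is an end.

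Suppose that $c\in A$ and that the string of $A$ does not contain the marker $y$. Flip this string. Then $y\in A$, and $r(y)\ge H-h\ge h(p-1,s)$ by \eqref{N2}. In the remaining cases, either $A$ and $y$ are the two ends of one string, or $A$ is inactive and there are at least two surplus members. So some string with a surplus end contains neither $A$ nor $y$. Flipping it gives $y\notin A$ and $g(y)\ge h$. In each case at most one edge at $y$ is lost, contradicting Claim~\ref{stuck}.

\medskip\noindent{\bf Case 2: $p=s=3$.}
Now $k=6$, $H=11$, $h=6$ and $g(y)=5$. Let $\HH'$ be the set of members of $\HH$ avoiding $y$, and let $L$ be the set of the six pairs $Q$ with $Q+y\in\HH$. Call a state \emph{spread} if $y\notin A$, $g(y)=5$, and two specified edges $yb_1,yb_2$ have $b_1,b_2\notin A$. Freezing $y$ and applying Lemma~\ref{oneend}(ii) gives a spread state.

In a spread state, write $A=\{a_1,a_2\}$ and let $z$ be the sixth color. Each $a_i$ has degree at most $2$ in $\HH'$; otherwise we freeze $y$ and $a_i$ and apply Lemma~\ref{three}. By \eqref{loss}, applied with $y$ frozen and $j=0$, the degrees of $a_1,a_2,z,b_1,b_2$ in $\HH'$ are at most $2,2,3,4,4$. They sum to $15$, so
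\begin{equation}\label{pattern}
\text{in every spread state these degrees are exactly }2,2,3,4,4.
\end{equation}
At least three of the five triples contain both $b_1$ and $b_2$. Hence, after renumbering,
\[
\HH'=\{a_1b_1b_2,\ a_2b_1b_2,\ zb_1b_2,\ a_1b_1z,\ a_2b_2z\}.
\]

Moving $A$ by $(a_i\,z)$, or moving $yb_i$ by $(b_i\,z)$, gives another spread state. By \eqref{pattern}, the other object of the block belongs to $\HH'$, so $L$ is unchanged. A sequence of such moves can place $A$ on any pair of $K-y$. We may therefore assume that $a_1a_2\notin L$. Then $L$ contains at least five of the eight pairs
\[
a_2z,\ a_2b_1,\ a_2b_2,\ b_2z\qquad\text{and}\qquad a_1z,\ a_1b_1,\ a_1b_2,\ b_1z.
\]
By symmetry it contains three pairs $Q$ of the first group. For these, $Q+y\in\HH$ and $Q+a_1\notin\HH$.

Consider $(y\,a_1)$. The block of $A$ contains one of $y,yb_1,yb_2$, since otherwise flipping it gives $y\in A$ and $r(y)\ge5>h(2,3)$, contrary to Claim~\ref{stuck}. Hence the block of one of the three triples $Q+y$ contains none of $A,y,yb_1,yb_2$. Flip it. This does not decrease $g(y)$, so $g(y)$ remains $5$ by Claim~\ref{stuck}. The new state is spread with the same $A,b_1,b_2$, but exactly one triple of $\HH'$ has been replaced by a different triple. This contradicts \eqref{pattern}.
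\end{proof}

\step{Step 2: Add the non-regular components}

Call a graph \emph{$k$-admissible} if it has no isolated edge and $n_d\le\binom{k-1}d$ for all $d$. Call it \emph{nearly $k$-admissible} if $k\ge8$, all its degrees lie in $\{q,q+1\}$ for some $q\in[2,k-3]$, and the same bounds hold except that the one for $d=\max\{q,3\}$ is exceeded by one.

\begin{LEM}\label{extend}
Let $G$ be $k$-admissible or nearly $k$-admissible. If the union of its regular components has a vd-edge-$k$-coloring, then so does $G$.
\end{LEM}

\begin{proof}
Let $G_0$ be a union of components that has a vd-edge-$k$-coloring, and let $C$ be a further, non-regular component. It suffices to color $G_0\cup C$. Note that $\Delta(G)\le k-1$. If $W$ omits a vertex of degree $p$, then there are at least $\binom kp-n_p+1$ holes of size $p$. This is at least $\binom{k-1}{p-1}+1$, or at least $\binom{k-1}{p-1}$ for the exceptional degree of a nearly admissible graph.

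Suppose we have a $W$-coloring and adjacent vertices $u,z\notin W$, where $u$ has degree $p\ge2$. Delete $uz$ and consider the system of Lemma~\ref{system}. At least two colors are now missing at $z$. Take two of them as markers, one being the former color of $uz$, and let $A=S_\varphi(u)$. By Lemmas~\ref{numbers} and~\ref{oneend}(i), we can recolor so that $A+b$ is a hole of size $p$ for some $b$ missing at $z$. Coloring $uz$ with $b$ gives a $(W+u)$-coloring. We call this \emph{inserting} $u$.

\medskip\noindent{\bf Case 1: $C$ has a leaf $w$.}
Let $v$ be the neighbor of $w$. Identify all leaves of $C$. As $n_1\le k-1$, Theorem~\ref{star} gives an edge-$k$-coloring of $C$ in which the leaves see distinct colors. Permute its colors so that they also differ from those at the leaves of $G_0$. Let $W$ consist of $V(G_0)$ and the leaves of $C$. Insert the other vertices of $C-v$ in order of nonincreasing distance from $v$; each has a neighbor outside $W$ at its turn. Then remove $w$ from $W$ and delete $vw$. There are at least two holes of size one, including the former color of $vw$. With this hole and one more as markers, Lemma~\ref{oneend}(i) gives a color for $vw$ that places both $v$ and $w$ in holes.

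\medskip\noindent{\bf Case 2: $C$ has no leaf and has a vertex $v$ of degree $k-1$.}
Color $C$ by Theorem~\ref{star}, start with $W=V(G_0)$, and insert all vertices of $C-v$ as above. No other vertex of $G$ has degree $k-1$, so we are done.

\medskip\noindent{\bf Case 3: All degrees in $C$ lie in $[2,k-2]$.}
Choose an edge $vw$ with $p=d_G(v)>q=d_G(w)$, and replace it by $k-p$ parallel edges. The maximum degree is then $k-1$, so Theorem~\ref{star} gives an edge-$k$-coloring. Starting with $W=V(G_0)$, insert all vertices of $C-v-w$ in order of nonincreasing distance from $\{v,w\}$. This is possible in the multigraph, since every vertex misses a color and the inserted vertices have their original degrees.

Now delete all $k-p$ edges between $v$ and $w$, and let $A=S_\varphi(v)$ and $B=S_\varphi(w)$. Of the $k-p+1$ colors outside $A$, at least $k-p$ are outside $B$. Hence $|B\setminus A|\le1$. Lemma~\ref{twoends} gives a recoloring and a color for $vw$ that places both ends in holes. These holes are distinct because $p\ne q$.
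\end{proof}

\step{Step 3: Color the regular components}

Theorem~\ref{main} says that every $k$-admissible graph has a vd-edge-$k$-coloring. We prove this by induction on $k$, the case $k=1$ being trivial. Vertices of different degrees are always distinguished. So by Lemma~\ref{extend}, we may assume that $G$ is $d$-regular, of order $n\le\binom{k-1}d$. The case $d=0$ is trivial, $d=1$ is excluded, and $d=2$ is covered by Theorem~\ref{known}. If $d\ge3$ and $k\le d+2$, then $G=K_{d+1}$, which is also covered. Hence we may assume $3\le d\le k-3$.

Put $\ell=n-\binom{k-2}d$. If $\ell\le0$, then $G$ is $(k-1)$-admissible, so assume $\ell\ge1$. We have $\ell\le\binom{k-2}{d-1}$. Also $\binom{k-2}d\ge(1-\frac d{k-1})n$, so $\ell<nd/(d+1)$. By Vizing's theorem, $G$ has a matching covering at least $\ell+1$ vertices. It suffices to find a matching $M$ such that $G-M$ has a vd-edge-$(k-1)$-coloring, since $M$ can then receive the color $k$.

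Let $m$ be the even number in $\{\ell,\ell+1\}$. If $m\le\binom{k-2}{d-1}$, take $M$ covering exactly $m$ vertices. Then $G-M$ is $(k-1)$-admissible, and induction applies.

Otherwise $\ell=\binom{k-2}{d-1}$ is odd and $n=\binom{k-1}d$. As $nd=(k-1)\ell$ is even, $k$ is odd. If $k=7$, then $\ell=10$; so $k\ge9$. Take $M$ covering $\ell-1$ vertices if $d=3$, and $\ell+1$ vertices if $d\ge4$. Then $G-M$ is nearly $(k-1)$-admissible, and $M$ is neither empty nor perfect. We may assume that some component of $G$ is partly covered by $M$; if not, replace one edge of $M$ by an edge of an uncovered component. Then $G-M$ has a component containing both degrees $d-1$ and $d$. The union of the regular components of $G-M$ is therefore $(k-1)$-admissible. Induction and Lemma~\ref{extend} give the required coloring of $G-M$. This proves Theorem~\ref{main}.\qed

\section{Proof of Theorem~\ref{reg}}

Since $G\ne K_n$, we have $n>d+1$, and so $\pi(G)\ge d+2$. Put $k=d+2$. It remains to construct the two colorings.

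\step{Part (i): Distinguishing sets}

There is $\eta=\eta(\ve)>0$ with $\binom k2-n\ge\eta k^2$. Given a $W$-coloring, let $\Gamma$ be the graph on $[1,k]$ whose edges are the pairs different from $\pb(u)$ for all $u\in W$. These are the complements of the holes of size $d$, and there are at least $\eta k^2$ of them. As $k$ is large, the K\H{o}v\'ari--S\'os--Tur\'an theorem~\cite{KST} shows that $\Gamma$ always contains a $K_{50,50}$ avoiding any ten given colors.

\begin{claim}\label{insert}
Let $u,u'\notin W$ be adjacent. Let $Y$ be a set of at most three colors that is disjoint from $\pb(u)+\varphi(uu')$ and does not contain $\pb(u')$. Then there is a $(W+u)$-coloring in which every color of $Y$ is used on the same edges as before.
\end{claim}

\begin{proof}
Let $b_1=\varphi(uu')$ and $b_2\in\pb(u')\setminus Y$. Delete $uu'$, regard $b_1,b_2$ as markers missing at $u'$, and let $Z$ be the triple missing at $u$. We need a state with $b_i\in Z$ and $Z-b_i\in\Gamma$ for some $i$. We use only transpositions that avoid $Y$.

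Take a $K_{50,50}$ in $\Gamma$ avoiding $Y$, $Z$ and $b_2$. Move the colors of $Z$, one at a time, into one of its sides, moving any marker on that color along with it. At most six edges are lost, so some color $x$ of the other side is adjacent to all of $Z$.

If $Z=\{b_1,b_2,c\}$, move $Z$ by $(c\,x)$. One of $xb_1,xb_2$ survives, and we are done. Otherwise $b_2\notin Z$. Move $b_2$ to $x$, and write $Z=\{b_1,c,c'\}$ so that $xc$ survives. Then move $Z$ by $(c'\,x)$. If its block contains $b_2$, then $Z-b_1=xc\in\Gamma$. If not, then $b_1,b_2\in Z$, and repeating the whole argument leads to the first case.
\end{proof}

Let $G_0$ be a union of components that has a vd-edge-$k$-coloring, and let $C$ be another component. Suppose that $G_0\cup C$ has no such coloring. Say that a coloring of $G_0\cup C$ has \emph{exception} $u$ if it is a $W$-coloring for $W=V(G_0\cup C)-u$. Fix $v\in V(C)$. Color $C$ by Vizing's theorem, and apply Claim~\ref{insert} with $Y=\emptyset$ to the vertices of $C-v$ in order of nonincreasing distance from $v$. This gives a coloring with exception $v$. By Lemma~\ref{balance}, applied to the single family $\Gamma$, we may assume $\delta(\Gamma)\ge2\eta k-2\ge\eta k$.

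Call an ordered pair $(z,w)$ of adjacent vertices, with $w\ne v$, \emph{flexible} if $\varphi(zw)$ is adjacent in $\Gamma$ to a color of $\pb(w)$. Each $w\ne v$ is the second vertex of at least $\eta k$ flexible pairs. Let $N_j$ be the ball of radius $j$ about $v$. For some $1\le j\le\log_2n$ we have $|N_{j+1}|\le2|N_j|$. So some $z\in N_{j+1}$ is the first vertex of at least $\eta k/4$ flexible pairs. Let $P$ be a shortest path from $v$ to $z$; its length is $O(\log k)$. We can thus choose a neighbor $w\notin V(P)$ of $z$ so that the following hold for $u=v$, where $c=\varphi(zw)$.
\begin{enumerate}[(C1)]
\item The coloring has exception $u$, and $\pb(u)\ne\pb(w)$.
\item The color $c$ is neither used on, nor missing at a vertex of, the part of $P$ from $u$ to $z$.
\item We have $cy\in\Gamma$ for some $y\in\pb(w)$.
\end{enumerate}
Choose $u\in V(P)$ as near to $z$ as possible such that some coloring satisfies (C1)--(C3). Let $e$ be the edge following $u$ on the path $P+zw$, and write $T=\pb(u)\cup\pb(w)\cup\{\varphi(e),c\}$. We use two operations, both of which preserve (C1)--(C3).

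\medskip\noindent{\bf Relocation.}
Choose at most three colors of $T$, where $c$ may be chosen only if $u=z$, and assign a side to each. We can arrange that $\Gamma$ contains all but at most $24$ edges of a $K_{50,50}$ that meets $T$ exactly in these colors, on the assigned sides. Moreover, $\pb(u)$, $\pb(w)$, $\varphi(e)$ and the edge $cy$ are kept.

To see this, start with a $K_{50,50}$ avoiding $T$. For each chosen color $t$, take a new color $t'$ on the assigned side. For $(t\,t')$, recolor the auxiliary components of Lemma~\ref{system} that contain $u$, $w$ or the Kempe chain of $e$, and flip the block of $cy$, whenever these exist. If the Kempe chain of $e$ is a cycle, recolor that cycle. Each component is recolored only once, and at most eight edges of $\Gamma$ are lost. Then interchange the names $t$ and $t'$ everywhere.

\medskip\noindent{\bf Sliding.}
Suppose that $\pb(u)=\{a,b\}$ and $ab'\in\Gamma$, where $b'\ne c$. Suppose also that $(b\,b')$ fixes $\pb(w)$ or maps it to an edge of $\Gamma$. Then we can change $\pb(u)$ to $\{a,b'\}$, keeping $\pb(w)$ and all edges of $\Gamma$ except $ab'$.

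Indeed, recolor the auxiliary path for $(b\,b')$ that starts at $u$. The result is not a vd-edge-$k$-coloring, so the other end of the path is the vertex of $W$ missing $\{a,b\}$. By (C1) this is not $w$. By our assumption on $\pb(w)$, the vertex $w$ is not an inner vertex of the path either.

\medskip
If $\pb(u)=\{a,b\}$ and $\pb(w)=\{a',b\}$, we can \emph{separate} these pairs without changing $\varphi(e)$. Relocate so that $a$ and $a'$ have a common neighbor $b'\notin T$, and slide $\pb(u)$ to $\{a,b'\}$.

Conversely, if $\pb(u)=\{a,b\}$ and $\pb(w)=\{y_1,y_2\}$ are disjoint, we can \emph{join them at $y_1$}. Relocate with $a,y_1$ on one side and $y_2$ on the other. Choose $x_1,x_2\notin T$ with $ax_2,x_1x_2,y_1x_2,x_1y_2\in\Gamma$. Then slide $\pb(u)$ through
\[
\{a,b\},\quad\{a,x_2\},\quad\{x_1,x_2\},\quad\{y_1,x_2\}.
\]
If $e$ had color $y_1$, it now has color $x_1$. Otherwise its color is unchanged.

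Suppose that $u\ne z$, and write $e=uu'$. Separate $\pb(u)$ and $\pb(w)$ if they meet. If $\varphi(e)\in\pb(w)$, join them at $\varphi(e)$ and separate them again. Now $Y=\pb(w)+c$ is disjoint from $\pb(u)+\varphi(e)$. Also $\pb(u')\not\subseteq Y$, since $u'$ sees $c$ and is distinguished from $w$. Remove $u'$ from $W$ and apply Claim~\ref{insert}. The colors of $Y$ stay on the same edges, so (C1)--(C3) hold for $u'$. This contradicts the choice of $u$.

Hence $u=z$. Write $\pb(w)=\{y,y'\}$ with $cy\in\Gamma$. By separating and joining, we may assume that $y'\in\pb(z)$. Relocate so that $c$ and $y'$ have a common neighbor $x\notin T$, and slide $\pb(z)$ to $\{y',x\}$. Finally, recolor $zw$ with $y'$. Then $z$ and $w$ miss the distinct pairs $cx$ and $cy$, which no other vertex misses. So $G_0\cup C$ has a vd-edge-$k$-coloring after all, and (i) follows by adding the components one at a time.

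\step{Part (ii): Distinguishing sums}

We prescribe the pair of colors missing at each vertex, as is done in~\cite{GSW} for $\chi'_{vd}$. We choose these pairs so that all but $O(\sqrt n)$ colors can be left to Theorem~\ref{onefac}.

Let $t$ be even with $\sqrt k\le t<\sqrt k+2$. Let $L=[1,t]$ and $R=[k-t+1,k]$, and let $P$ be the set of multiples of $t$ in $[2t,k-t]$. Then $k/t-3<|P|\le t$. Put $C=L\cup P\cup R$. As $n$ is large, we have $d\ge n/2+4t$ and $k\le n\le2k-8t$.

\begin{claim}\label{pairs}
There is a graph $F$ on $[1,k]$ with $n$ edges, all with different sums, in which every degree is at most $2t$ and is congruent to $n$ modulo $2$. Moreover, every color outside $C$ has at most one neighbor, and that neighbor lies in $C$.
\end{claim}

\begin{proof}
The pairs between $P$ and $L$ have distinct sums, all at most $k$. The pairs between $P$ and $R$ have distinct sums in $[k+t+1,2k-t]$. Each of these two complete bipartite graphs contains edge-disjoint $4$-cycles with at least $(|P|-1)t\ge k-4t$ edges in total. Split $[k-8,k]$ into three intervals of length three. The three triangles on them have nine distinct sums, all greater than $2k-t$.

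If $n$ is even, take $j\in[0,3]$ of the triangles, where $3j\equiv n\pmod4$, and $(n-3j)/4$ of the $4$-cycles.

If $n$ is odd, then $d$ and $k$ are even. Split $[t+1,k]$ into consecutive intervals $I_1,\ldots,I_t$ of odd lengths at most $t+1$, and join each $i\in L$ to all of $I_i$. These $k-t$ edges have distinct sums, all at most $k+t$, and they give every color odd degree. We need $n-k+t\in[t,k-4t]$ more edges. Take them as before, from the triangles and the $4$-cycles between $P$ and $R$.

The remaining properties are immediate in both cases.
\end{proof}

Assign the edges of $F$ bijectively to the vertices of $G$. Let $X_c$ be the set of vertices whose pair contains $c$. For each $c\in C$ in turn, give the color $c$ to a perfect matching of $G-X_c$ consisting of uncolored edges. Such a matching exists by Dirac's theorem, because $n-|X_c|$ is even and the uncolored part of $G-X_c$ has minimum degree at least
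\[
d-3t-|X_c|\ge\tfrac12(n-|X_c|).
\]

Let $D=k-|C|\ge(n+1)/2$. In the uncolored graph, a vertex has degree $D$ if its pair lies in $C$, and degree $D-1$ otherwise. If $n$ is even, this graph is $D$-regular, and Theorem~\ref{onefac} colors it with the $D$ colors outside $C$.

If $n$ is odd, exactly $D$ vertices have degree $D-1$, namely one vertex $v_c\in X_c$ for each $c\notin C$. Join a new vertex $v^*$ to them and apply Theorem~\ref{onefac}. Give the color $c$ to the perfect matching containing $v^*v_c$, and delete $v^*$.

In both cases every vertex misses exactly its assigned pair. These pairs have distinct sums, so we have an sd-edge-$(d+2)$-coloring of $G$. This proves Theorem~\ref{reg}.\qed

\end{document}
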